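\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ev}{\operatorname{ev}}
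\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\mni}{\medskip\noindent}

\title{A Faithful Field Factor in the Quantum Cohomology of Rationally Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective manifold is rationally connected if and only if its big quantum cohomology has a one-dimensional factor into which the whole even cohomology injects. Thus, on a rationally connected manifold, any finite list of nonzero even classes occurs in a nonzero Gromov-Witten invariant of any prescribed genus. The case of two point classes in genus $0$ gives Koll\'ar's conjecture on symplectic deformation invariance in all dimensions.
\end{abstract}

\maketitle

\section{Statement of Results}

\noindent
Theorem \ref{thm-main} characterizes rational connectedness by the structure of quantum cohomology. Theorem \ref{thm-GW} gives the consequences for Gromov-Witten invariants and for the following conjecture, whose analogue for uniruledness is a theorem of Koll\'ar and Ruan, \cite{KLow}, \cite{Ruan}.

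\begin{conj}[Koll\'ar]\label{conj-K}
A compact K\"ahler manifold that is symplectically deformation equivalent to a rationally connected one is rationally connected.
\end{conj}

\noindent
Following work of Voisin, \cite{Voisin}, Zhiyu Tian settled dimension $3$, \cite{Tian1}. Starr proved the conjecture for $G/P$ and for complete intersections of low degree in $G/P$, \cite[Theorems 1.5 and 1.18]{Starr}. The strongest result in arbitrary dimension that we know in the literature is due to Jingcao Wu, who also treats certain manifolds with semiample anticanonical bundle.

\begin{thm}[Wu]\cite{Wu}
Every projective manifold that is symplectically deformation equivalent to a Fano manifold is rationally connected.
\end{thm}

\noindent
Denote by $\eta$ the class of a point. It is also expected that every rationally connected manifold has a nonzero genus $0$ invariant with two insertions of $\eta$, allowing a class from the moduli space of curves, \cite[Conjecture 1.1]{Tian2}, \cite[Question 1.11]{Starr}. Tausik proved this for toric manifolds, \cite{Tausik}, and Wu and Zhou proved it for threefolds, \cite{WZ}. We prove a structure theorem that contains this as its first special case.

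\begin{defn}[Field factors]
Let $X$ be a projective manifold, let $\HH=H^{\mathrm{even}}(X;\CC)$, and let $\Lambda$ be the Novikov ring. The \textbf{big quantum cohomology} $QH(X)$ is $\HH$ with the product $*_\tau$ at a formal point $\tau\in\HH$, with scalars extended to an algebraic closure of the fraction field of $\Lambda[[\tau]]$. A \textbf{field factor} is an idempotent $\be$ that spans a one-dimensional ideal. It is \textbf{faithful} if $a*_\tau\be\neq0$ for every nonzero $a\in\HH$.
\end{defn}

\begin{thm}[Faithful field factor]\label{thm-main}
A connected, complex projective manifold $X$ is rationally connected if and only if $QH(X)$ has a faithful field factor.
\end{thm}

\noindent
In particular, no quantum product of nonzero classes in $\HH$ vanishes, and no such class is nilpotent.

\begin{thm}[Nonvanishing and symplectic invariance]\label{thm-GW}
Let $X$ be a rationally connected, compact K\"ahler manifold.

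\noindent\textbf{1.}
For every $g\geq0$, every $k\geq2$, and all nonzero $a_1,\dots,a_k\in\HH$, there is a nonzero Gromov-Witten invariant of genus $g$ with insertions $a_1,\dots,a_k,b_1,\dots,b_r$, for some $r\geq1$ and $b_j\in\HH$, in which the stabilization of the domain with its first $k+1$ marked points is fixed.

\noindent\textbf{2.}
For all nonzero $a_1,a_2\in\HH$, some primary invariant $\langle a_1,a_2,b_1,\dots,b_r\rangle_{0,\beta}$ is nonzero. The classes $\beta$ of nonzero primary invariants $\langle\eta,b_1,\dots,b_r\rangle_{0,\beta}$ span $H_2(X;\QQ)$.

\noindent\textbf{3.}
Every compact K\"ahler manifold that is symplectically deformation equivalent to $X$ is projective and rationally connected. Thus Conjecture \ref{conj-K} holds.
\end{thm}

\noindent
By Part 2, Starr's spanning criterion for rational connectedness, \cite[Theorem 1.10(1)]{Starr}, is necessary as well as sufficient.

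\begin{rmk}
Usher proved that if the big quantum cohomology of a closed symplectic manifold generically has a field factor, then the universal cover of its Hamiltonian group carries a Calabi quasimorphism, \cite{Usher}. By Theorem \ref{thm-main}, this applies to every K\"ahler form on every rationally connected manifold.
\end{rmk}

\begin{rmk}
For the manifolds that he treats, Starr also produces covering families of rational surfaces. We do not extend that part of his theorem.
\end{rmk}

\section{Approaches to rational connectedness}

\noindent
Both Starr and Wu use positivity of the psi class on spaces of rational curves through a general point. Their hypotheses control the components whose general member is reducible. Without such hypotheses, these components can cancel the contribution of the free curves exactly; Wu gives examples.

\mni
We remove those components. Section \ref{sec-main} defines a \emph{main class} on the graph space, and shows that passing from the virtual class to the main class only changes $\tau$ and the frame of the quantum connection. Over a general point the main class is the fundamental class of the closure of the free curves (Section \ref{sec-discs}), and it obeys an exponential bound (Section \ref{sec-growth}). For a fibration over $\PP^1$ with a free section, we deduce that the class that counts sections is not nilpotent (Section \ref{sec-sections}). Finally, we apply this to a fibration with fiber $X\times X$ whose monodromy exchanges the factors (Section \ref{sec-proof}).

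\mni
Several ideas come from elsewhere. Polynomiality on graph spaces and its use through Birkhoff factorization are due to Givental, \cite{Givental}, \cite{CG}; see also \cite{CK}. Equivariant volumes of spaces of based maps appear in \cite{Braverman}. The finite-dimensional model in Proposition \ref{prop-bound} follows Drinfeld's use of Newton's method, \cite{Drinfeld}. The estimate in Proposition \ref{prop-conv} is Iritani's, \cite{Iritani}. Studying Conjecture \ref{conj-K} through invariants of sections was proposed by Zhiyu Tian, \cite{Tian2}, and the class that counts sections is an analogue of Seidel's element, \cite{Seidel}. Encoding maps from a double cover as maps to a symmetric square is familiar from \cite{Costello}.

\section{Gromov-Witten invariants}

\noindent
Until Section \ref{sec-sections}, $X$ is any connected projective manifold, of dimension $n$. Fix an embedding $X\subset\PP^L$ such that $T_X(1)$ and $\Omega_X(1)$ are globally generated, and let $\omega$ be the hyperplane class. Curve classes are taken modulo torsion. Put $|\beta|=\omega\cdot\beta$ and $d(\beta)=c_1(X)\cdot\beta$. The number of effective classes with $|\beta|\leq N$ is bounded by a polynomial in $N$. In estimates, $C$ is a constant independent of $\beta$ and $N$, which may change from line to line.

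\mni
The ring $\Lambda$ consists of formal sums $\sum c_\beta q^\beta$ over effective classes. Let $K$ be an algebraic closure of its fraction field. For $D\in H^2(X)$, let $\vartheta_D$ be the derivation $q^\beta\mapsto(D\cdot\beta)q^\beta$. For $b\in\HH$, let $\partial_b$ be differentiation of $\tau$ in the direction $b$. Write $(\ ,\ )$ for the Poincar\'e pairing, $\phi_j,\phi^j$ for dual bases, and
$$
\lla\cdots\rra=\sum_{\beta,r}\frac{q^\beta}{r!}\langle\cdots,\tau^{\otimes r}\rangle_{0,\beta},\qquad
\bJ(\tau)a=a+\sum_j\lla a,\tfrac{\phi_j}{z-\psi}\rra\phi^j .
$$
The following identities are standard, \cite{Givental}:
\begin{equation}\label{eq-J}
\begin{gathered}
z\partial_b\bJ=\bJ\circ(b*_\tau),\qquad (z\vartheta_D+D)\bJ=\bJ\circ(D*_\tau),\\
\bJ(-z)^*\bJ(z)=1,\qquad \bJ(\tau)1=1+\tau/z+O(z^{-2}).
\end{gathered}
\end{equation}

\begin{defn}[Bounded series]
For a Laurent polynomial $c=\sum c_jz^j$, put $\|c\|_N=\sum|c_j|N^{-j}$. Let $\BB$ be the set of series $\sum c_\beta(z)q^\beta$ with \emph{polynomial} coefficients such that, for some $C$, $\|c_\beta\|_{|\beta|}\leq C^{|\beta|}$ for all $\beta\neq0$. Let $\BB_0\subset\Lambda$ consist of those that do not involve $z$. We call these \textbf{convergent}.
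\end{defn}

\noindent
On polynomials, $\|\cdot\|_N$ is submultiplicative and decreases with $N$. Thus $\BB$ is a ring containing $\BB_0[z]$, and a matrix over $\BB$ that is the identity modulo $q$ is invertible over $\BB$.

\mni
Let $T=\CC^\times$ act on $\PP^1$ so that the coordinate $t$ has weight $1$. Our convention is that the divisor of a function of weight $j$ has equivariant class $jz$. When only the fixed locus is proper, integrals and pushforwards are defined by localization.

\section{The Main Class of the Graph Space}\label{sec-main}

\noindent
Let $\fM_r$ be the stack of $r$-pointed, prestable curves of genus $0$ with a map of degree $1$ to $\PP^1$ and a label in $\ZZ_{\geq0}$ on each contracted component. Components with label $0$ must have at least three special points. The component that is not contracted is the \textbf{core}. Labels add when a node is smoothed, and they are forgotten when a component merges with the core. This stack and its universal curve $\mathcal C$ are smooth. Each node $\nu$ cuts off a \textbf{tail} from the core. Locally on $\fM_r$, that tail sweeps out a divisor $E_\nu\subset\mathcal C$. Define
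$$
E=\sum_\nu(\text{sum of the labels on the tail at }\nu)\,E_\nu .
$$
The degree of $\OO(-E)$ on a contracted component equals its label.

\mni
The graph space $G=G_{r,\beta}=\overline{\mathcal M}_{0,r}(X\times\PP^1,(\beta,1))$ maps to $\fM_r$, with $\omega$-degrees as labels. It is the truncation of an open substack of the derived mapping stack $\operatorname{Map}_{\fM_r}(\mathcal C,X)$, and this derived structure gives its virtual class. Denote the map to $X$ by $u$. Restricting $u$ to $E$ defines
$$
\rho:G\longrightarrow\fL:=\operatorname{Map}_{\fM_r}(E,X).
$$
The morphism $E\to\fM_r$ is not flat, but it is proper and of finite Tor-amplitude. For such a source and a projective target, the derived mapping stack is a derived Artin stack, \cite[Theorem 5.1.1]{HLP}. The tangent complexes of $\fL\to\fM_r$ and of $\rho$ are $R\Gamma(E,u^*T_X)$ and $R\Gamma(u^*T_X(-E))$. Both are perfect and lie in degrees $\leq1$, so both morphisms are quasi-smooth.

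\mni
We use the Gysin maps of quasi-smooth morphisms in rational Borel-Moore homology. They are compatible with composition, base change, and products, \cite{Khan}. In particular $[G]^{\mathrm{vir}}=\rho^![\fL]^{\mathrm{vir}}$. Also $[\fL]^{\mathrm{vir}}=\sum_im_i\,0^![\mathfrak C_i]$, where $\sum m_i[\mathfrak C_i]$ is the cycle of the intrinsic normal cone, \cite{BF}, \cite{AP}. All of this is $T$-equivariant.

\begin{defn}[Main class]
Let $\nu_i$ be the number of nodes of the curve at the generic point of $\mathfrak C_i$. For an indeterminate $\lambda$, define
$$
[G]^\lambda=\rho^!\sum_im_i\lambda^{\nu_i}\,0^![\mathfrak C_i].
$$
The \textbf{main class} is $[G]^0$.
\end{defn}

\noindent
Thus $[G]^1$ is the virtual class. Over the locus of smooth curves, $E$ is empty and $\fL\to\fM_r$ is an isomorphism. Let $\fL^0$ be the closure of this locus in $\fL$. The only $\mathfrak C_i$ with $\nu_i=0$ is the entire normal bundle stack over $\fL^0$. Hence $[G]^0=\rho^![\fL^0]$.

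\mni
A superscript $\circ$ denotes the open substack where no tail or marking lies over $t=\infty$. On $G^\circ$ there is a map $\ev_\infty$ to $X$, and the fixed locus is proper. Define
$$
I^\lambda(\tau)=\sum_{\beta,r}\frac{q^\beta}{r!}\,\ev_{\infty*}\Big(\prod_{i=1}^r\ev_i^*\tau\cap[G^\circ_{r,\beta}]^\lambda\Big),\qquad
\bI^\lambda(\tau)a=z\partial_aI^\lambda(\tau).
$$
The coefficient of each monomial in $q,\tau$ is a polynomial in $\lambda,z,z^{-1}$. Modulo $q$, the operator $\bI^\lambda$ is cup product with $\exp(\tau/z)$. Virtual localization gives $\bI^1=\bJ$, as in \cite{Givental}.

\begin{prop}[Polynomiality]\label{prop-poly}
Let $\Theta$ be one of $1$, $z\partial_b$, $z\vartheta_D+D$, $z\partial_\lambda$. Then $\bI^\lambda(-z)^*\,\Theta\bI^\lambda(z)$ has no negative powers of $z$.
\end{prop}

\begin{proof}
Consider the family of curves $t^{-1}t'^{-1}=c$ in $\PP^1\times\PP^1$, where $t'$ has weight $-1$ and $c\in\Aa^1$. For $c\neq0$ the fiber is $\PP^1$. For $c=0$ it is two lines glued at $\infty$. Repeat the constructions above in this family, allowing no tail or marking over the node. This gives $\widetilde G\to\widetilde\fL\to\Aa^1$, which is a trivial family over $c\neq0$.

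The stack $\widetilde\fL$ depends only on a neighborhood of the tails and markings, and $t,t'$ are coordinates on the fibers. Therefore a neighborhood of $\{c=0\}$ in $\coprod\fL^\circ\times\fL^\circ\times\Aa^1$ is \'etale over $\widetilde\fL$, isomorphically over $c=0$. Here the union is over distributions of the markings. The intrinsic normal cone of a product is the product of the cones, and numbers of nodes add. So $[\widetilde G]^\lambda$ restricts at $c=1$ to $[G]^\lambda$. At $c=0$, where $\widetilde G$ is a union of spaces $G^\circ\times_XG^\circ$, it restricts to the diagonal pullback of $[G^\circ]^\lambda\times[G^\circ]^\lambda$.

The fixed locus of $\widetilde G$ is a proper, constant family over $\Aa^1$. Thus localized integrals do not depend on $c$. At $c=1$ they are polynomial in $z$, since $G$ is proper. At $c=0$, the generating function with $\tau$ inserted at all markings is $(I^\lambda(z),I^\lambda(-z))$. An additional marking with insertion $a\cdot[t=0]$ applies $z\partial_a$ to the first factor, and one with $a\cdot[t'=0]$ applies $-z\partial_a$ to the second. The pushforward of $u^*D\cdot[t=0]$ from the universal curve restricts on a fixed component to $D+z(D\cdot\beta_1)$, where $\beta_1$ is the class lying over $t=0$. So inserting it applies $z\vartheta_D+D$ to the first factor.

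For $z\partial_\lambda$, pull back along the finite, unramified map from the stack of curves with a chosen node of a tail. The generic point of $\mathfrak C_i$ has a preimage of degree $\nu_i$. Give the closure of that preimage the coefficient $m_i\lambda^{\nu_i-1}$. The resulting class pushes forward to $\partial_\lambda[\widetilde G]^\lambda$. Multiply it by the pullback of $[t=0]$ under the position of the chosen node. At $c=0$ this retains exactly the nodes on the first line, with a factor $z$. So it applies $z\partial_\lambda$ to the first factor.
\end{proof}

\begin{prop}\label{prop-compare}
There exist $\tilde\tau\in\HH\otimes\Lambda[[\tau]]$ and a matrix $U(\tau)$ over $\CC[z][[q,\tau]]$, with $\tilde\tau\equiv\tau$ and $U\equiv1$ modulo $q$, such that $\bI^0(\tau)U(\tau)=\bJ(\tilde\tau)$.
\end{prop}

\begin{proof}
The matrix $\bI^\lambda(-z)^*\bI^\lambda(z)$ is polynomial in $z$ and is the identity modulo $q$. So its inverse is also polynomial, and Proposition \ref{prop-poly} gives
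$$
z\partial_b\bI^\lambda=\bI^\lambda A_b,\qquad z\partial_\lambda\bI^\lambda=\bI^\lambda A_\lambda
$$
with $A_b,A_\lambda$ polynomial in $z$. By equality of mixed partials, these matrices commute at $z=0$. Modulo $q$ we have $A_b=b\smile$ and $A_\lambda=0$. Hence the vectors $A_b(0)1$ form a basis as $b$ runs over a basis. So there is $v\in\HH[\lambda][[q,\tau]]$, zero modulo $q$, with $(A_\lambda+A_v)(0)1=0$. By commutativity, $(A_\lambda+A_v)(0)$ kills every $A_b(0)1$, and so it is zero.

Solve $d\tau/d\lambda=v$ and $dU/d\lambda=U(A_\lambda+A_v)/z$ order by order in $q$, with initial values $\tau$ and $1$. The solutions are polynomial in $\lambda$ and $z$ at each order, and $\bI^\lambda(\tau(\lambda))=\bI^0(\tau)U$. Set $\lambda=1$.
\end{proof}

\begin{notat}\label{notat-main}
Set $\tau=0$, and write $M=\bI^0(0)$, $U=U(0)$, $\hat\tau=\tilde\tau(0)$, and $J=\bJ(\hat\tau)$. Thus $J=MU$. Write $*$ for $*_{\hat\tau}$. By \eqref{eq-J},
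\begin{equation}\label{eq-B}
(z\vartheta_D+D)J=JB_D,\qquad B_D=(D+\vartheta_D\hat\tau)*.
\end{equation}
The two \textbf{point functionals} are $f(a)=(\eta,Ma)$ and $F(a)=(\eta,Ja)=f(Ua)$.
\end{notat}

\section{Discs and Transversality}\label{sec-discs}

\noindent
Fix $\beta$ and an integer $m\geq|\beta|$. On each curve in $G^\circ$, the degree of $\OO(m\infty-E)$ on every component is at least that of $u^*\OO(1)$. Thus
\begin{equation}\label{eq-van}
H^1\big(u^*T_X(m\infty-E)\big)=0 .
\end{equation}
Let $P$ be the vector bundle on $G^\circ$ of principal parts of order $\leq m$ of $u^*T_X$ at $\infty$. By \eqref{eq-van}, the normal bundle stack of $\rho$ is the quotient of $P$ by the bundle $H^0(u^*T_X(m\infty-E))$. Therefore
$$
[G^\circ]^0=0_P^![\fc],
$$
where the effective, $T$-invariant cycle $\fc$ on $P$ is the pullback of the intrinsic normal cone of $G^\circ\times_\fL\fL^0\to\fL^0$. We describe $\fc$ locally.

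\mni
Let $\xi\in G^\circ$. Choose holomorphic coordinates $v$ on a ball around $u(\infty)$. Choose $R$ so that over $|t|\geq R$ there are no tails or markings, and $u$ takes values in a smaller ball. A \textbf{disc} near $\xi$ is a deformation of the part of $\xi$ over $|t|<2R$ for which the Laurent series of $v\circ u$ on $R<|t|<2R$ has the form $\sum_{j\leq m}\alpha_jt^j$. Put $\alpha=(\alpha_1,\dots,\alpha_m)\in\CC^{nm}$.

Subtracting $\sum_{j\geq1}\alpha_jt^j$ makes $v\circ u$ holomorphic at $\infty$. So a disc is the same as a compact curve in the manifold obtained by regluing a neighborhood of the graph of $u$ by this translation. Thus discs are parameterized by a germ $\DD$ of an analytic Deligne-Mumford stack, \cite{Douady}, and this germ does not depend on $R$. Let $\DD^{\mathrm{sm}}$ be the locus of discs with smooth domain, and let $\DD^0$ be its closure. Along a compact subset of $G^\circ$ for which one ball suffices, these germs glue. The result is separated, by uniqueness of stable limits.

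\begin{lem}\label{lem-disc}
The space $\DD^{\mathrm{sm}}$ is smooth of pure dimension $n(m+1)+d(\beta)+r$. Near $\xi$, the stack $G^\circ\times_\fL\fL^0$ is the zero locus of $\alpha$ in $\DD^0$, and $\fc$ is the cycle of its normal cone.
\end{lem}

\begin{proof}
The formal completion of $\DD$ at $\xi$ parameterizes deformations with a nilpotent pole of order $\leq m$ at $\infty$. As a derived deformation problem over $\fM_r$, it has tangent complex $R\Gamma(u^*T_X(m\infty))$, and $G^\circ$ is the derived zero locus of $\alpha$, with normal bundle $P$. Restriction to $E$ maps it to $\fL$, with relative tangent complex $R\Gamma(u^*T_X(m\infty-E))$. By \eqref{eq-van}, this map is formally smooth. So $\DD^0$ is the pullback of $\fL^0$, and we have factored $\rho$ as an embedding followed by a smooth map. This factorization computes the intrinsic normal cone. The dimension follows from Riemann-Roch.
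\end{proof}

\begin{prop}[Transversality]\label{prop-trans}
Over a dense open subset of $X$, with respect to $\ev_\infty$, the main class of $G^\circ_{r,\beta}$ is the fundamental class of the closure of the locus of maps with smooth domain.
\end{prop}

\begin{proof}
A map from $\PP^1$ of class $\beta$ through a general point is unobstructed. So it suffices to show that, for $p$ outside a set of measure zero, every point $w$ of $G^\circ\times_\fL\fL^0$ over $p$ is a limit of points of $G^\circ$ with smooth domain. Indeed, the exceptional $p$ form a constructible set. Countably many germs $\DD$ cover $G^\circ$, so we may work in a uniformizing chart of one of them.

Let $\epsilon_\nu$ be the smoothing parameters of the nodes. Take a resolution $\mu:\DD'\to\DD^0$ on which the ideals $(\epsilon_\nu)$ and $(\alpha)$, where nonzero, are monomial with respect to one normal crossings divisor. By Sard's Theorem, we may assume that $\alpha_0(w)=v(p)$ is a regular value of $\alpha_0$ on every stratum, including the open one. Near each point of $\mu^{-1}(w)$ there are then logarithmic vector fields $\theta_1,\dots,\theta_n$ for which the $\theta_i(\alpha_0)$ are the standard basis of $\CC^n$. These fields preserve the ideal $(\alpha)$. Let $\Xi(t)$ be the matrix whose columns are the Laurent series $\theta_i(v\circ u)$. On $\mu^{-1}(w)$ it equals $1+O(t^{-1})$.

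Enlarge $R$ and shrink the neighborhoods, so that $\Xi$ is close to $1$ in the algebra of absolutely convergent Laurent series on the boundary circle. Then the operator $g\mapsto(\Xi g)_{\geq0}$, which keeps the nonnegative powers of $t$, is invertible on vectors of absolutely convergent power series. So for every $\gamma\in\CC^{nm}$ there are holomorphic functions $g_i(t)$ on the disc, depending holomorphically on the point of $\DD'$, with $(\Xi g)_{\geq0}=\sum_{j=1}^m\gamma_jt^j$.

We claim that $\sum g_i(t)\theta_i$ is again a first-order deformation of the family of discs. Deformations that preserve the ideals $(\epsilon_\nu)$ are locally trivial on the curve. They are classified by the hypercohomology $\mathbb H^0$ of the complex
$$
T^{\log}\longrightarrow u^*T_X\oplus t^*T_{\PP^1}
$$
in degrees $-1,0$, where $T^{\log}$ is the relative tangent bundle of the curve, logarithmic at nodes and markings. The differential is linear over holomorphic functions, so $\mathbb H^0$ is a module over functions of $t$. By the choice of $g$, the pole still has order $\leq m$. This proves the claim. We obtain a holomorphic derivation $\OO_\DD\to\OO_{\DD'}$ that sends $\alpha$ to $\gamma$ and sends each $\epsilon_\nu$ into $(\epsilon_\nu)$.

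Give $\DD^{\mathrm{sm}}$ the metric induced by a local embedding of $\DD$, plus $\sum|d\epsilon_\nu/\epsilon_\nu|^2$. Since $\mu^{-1}(w)$ is compact, we have shown that near $w$ the differential of $\alpha$ on $\DD^{\mathrm{sm}}$ has a right inverse of bounded norm. Take $w'\in\DD^{\mathrm{sm}}$ close to $w$, and lift the segment from $\alpha(w')$ to $0$ orthogonally to the fibers. The lift has length $O(|\alpha(w')|)$. So it stays near $w$, and every $\log|\epsilon_\nu|$ stays bounded along it. Hence it exists to the end, and its endpoint is a point of $G^\circ$ with smooth domain. These endpoints tend to $w$ as $w'$ does.
\end{proof}

\section{Growth of the Main Class}\label{sec-growth}

\noindent
Write $e=|\beta|$. The line bundle $u^*\OO(1)(E)$ has degree $0$ on contracted components, so it descends to $\PP^1$. On $G^\circ$, the homogeneous coordinates $x_0,\dots,x_L$ therefore give polynomials
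\begin{equation}\label{eq-s}
s_i(t)=\sum_{j=0}^es_{ij}t^{e-j}.
\end{equation}
Here $s_{ij}$ is a section of $\ev_\infty^*\OO(1)$ of weight $j$, and $s_{i0}=x_i(u(\infty))$. Together with the positions $t_1,\dots,t_r$ of the markings, they define a proper map from $G^\circ$ to a vector bundle over $X$. This is Givental's map to the space of quasimaps, \cite{Givental}.

\begin{lem}\label{lem-degen}
Let $V=\bigoplus V_i$ be a sum of equivariant line bundles on a projective variety with trivial $T$-action. Every effective, invariant cycle on $V$ is equivariantly rationally equivalent to a cycle $\sum_I[V_I|_{Z_I}]$, where $V_I=\bigoplus_{i\in I}V_i$ and the $Z_I$ are effective cycles on the base. In each affine chart that trivializes the $V_i$, the degree of the new cycle is at most that of the old one.
\end{lem}

\begin{proof}
Scale the summands one at a time, and pass to the limit each time. The result is invariant under all of the scalings, so it has the stated form. Degrees in affine space do not increase in a limit.
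\end{proof}

\begin{prop}\label{prop-bound}
For $|\beta|\leq N$, the coefficients of $q^\beta$ in $M$ and in $z\partial_b\bI^0|_{\tau=0}$ have norm $\|\cdot\|_N$ at most $C^N$.
\end{prop}

\begin{proof}
In a homogeneous basis, each entry is a monomial in $z$ with exponent $O(e)$. Since $(N/e)^e\leq\exp(N)$, it suffices to bound the entries by $C^e$ at $z=1/e$, for $e\geq1$. Take $m=e$. Up to a factor $z^r$, with $r=1$ or $2$, an entry is the integral over $\fc$ of the Euler class of $P$ times a fixed class from $X^{r+1}$.

\mni
\textbf{Step 1. Reduction to a degree bound.}
Embed $T_X$ as a subbundle of a sum of copies of $\OO(1)$. This embeds $P$ in a sum of copies of $\ev_\infty^*\OO(1)$ with weights $-1,\dots,-e$. Together with \eqref{eq-s} and the $t_i$, it gives a proper map from $P$ to a sum $V$ of line bundles on $X^{r+1}$. The weights of $V$ are nonzero, lie in $[-e,e]$, and have bounded multiplicity. Let $\bar\fc$ be the pushforward of $\fc$. We will show that $\bar\fc$ has degree $\leq C^e$ in each of finitely many fixed affine charts.

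Granting this, Lemma \ref{lem-degen} gives $\sum\deg Z_I\leq C^e$. The entry is a sum of integrals over $Z_I$ of the fixed class times $\operatorname{Eul}(P)/\operatorname{Eul}(V_I)$. Both Euler classes are products of factors $jz+x$, where $x$ is a Chern root of a fixed bundle. At $z=1/e$, the product of the numbers $|jz|$ over any set of these factors lies between $(e!/e^e)^C$ and $1$. The nilpotent terms contribute a factor that is polynomial in $e$. This gives the bound.

\mni
\textbf{Step 2. Coordinates on discs.}
Choose the charts for $u(\infty)$ so that on each, in suitable coordinates, $x_0\neq0$, the manifold $X$ is cut out by forms $R_1,\dots,R_{L-n}$, and $\Delta=\det(\partial R_j/\partial x_i)_{i>n}$ does not vanish. Use $v=(x_1,\dots,x_n)/x_0$. As in \eqref{eq-s}, a disc gives holomorphic functions $S_0,\dots,S_L$ of $t$. Normalize them so that $S_0$ is a monic polynomial $Q$ of degree $e$. Let $s_i$ be the remainder of $S_i$ modulo $tQ$. This extends \eqref{eq-s}, and
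\begin{equation}\label{eq-S}
(S_1,\dots,S_n)=(s_1,\dots,s_n)+Q\sum_{j=1}^e\alpha_jt^j .
\end{equation}
Let $\Phi$ be the holomorphic map on $\DD^0$ that records $s$, $\alpha$, the positions $t_i$, and the images $y_i\in X$ of the markings. It is injective on $\DD^{\mathrm{sm}}$, since it determines $v\circ u$.

\mni
\textbf{Step 3. Equations for discs.}
We claim that the images of all such germs lie in one algebraic set $\mathcal W$ of pure dimension $\dim\DD^0$ and of degree $\leq C^e$. Adjoin to $(s,\alpha,t_i,y_i)$ a monic polynomial $B$ of degree $e\deg\Delta$, and put $\Pi=tQB\prod(t-t_i)$. Adjoin also polynomials $\bar S_{n+1},\dots,\bar S_L$ of degree $<3\deg\Pi$. Define $\bar S_0=Q$, and define $\bar S_1,\dots,\bar S_n$ by \eqref{eq-S}. Let $\Sigma$ be the set of solutions of
\begin{gather*}
\bar S_i\equiv s_i \bmod tQ,\qquad R_j(\bar S)\equiv0\bmod\Pi^3,\\
\Delta(\bar S)\equiv0\bmod B,\qquad y_i\wedge\bar S(t_i)=0 .
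\end{gather*}
Adjoin the quotients and the powers of the $t_i$ as further unknowns. Then these are $O(e)$ equations of bounded degree. By B\'ezout's inequality, the degrees of the components of $\Sigma$ have sum $\leq C^e$.

A point of $\DD^{\mathrm{sm}}$ lifts holomorphically to $\Sigma$: take for $B$ the Weierstrass polynomial of $\Delta(S)$, and write $S=\bar S+\Pi^3g$. Conversely, consider a nearby point of $\Sigma$, marked by primes, and put $S'=\bar S'+\Pi'^3g$. On a closed disc, $R_j(S')$ is $\Pi'^3$ times a small function, and $\Delta(S')$ is $B'$ times a unit. Seek an exact solution by adding $\Pi'B'\zeta$ to the last $L-n$ coordinates. Multiply the equations by the adjugate of the Jacobian matrix, and divide by $\Pi'B'^2$. They become
$$
(\text{unit})\cdot\zeta+O(\zeta^2)=\text{small},
$$
which has a small solution by the contraction principle. This solution is a nearby smooth disc. It has the prescribed $(s',\alpha',t_i',y_i')$, because the correction is divisible by $\Pi'$. So the germ of $\Sigma$ projects onto the germ of $\Phi(\DD^{\mathrm{sm}})$. Take for $\mathcal W$ the union of the closures of those projections of components of $\Sigma$ that have dimension $\dim\DD^0$.

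\mni
\textbf{Step 4. The cone.}
By Lemma \ref{lem-disc}, $\fc$ is the limit of the graphs of $\alpha/c$ on $\DD^0$ as $c\to0$. Glue the germs $\DD^0$ along a fiber of $\Phi|_{G^\circ}$, which is compact. After shrinking, $\Phi$ is proper and has degree one onto a union of local branches of $\mathcal W$. Specialization commutes with proper pushforward. So the pushforward of $\fc$ is at most the limit of $\mathcal W$ under scaling of $\alpha$, and it has degree $\leq C^e$.

Finally, on our chart the embedding of $T_X$ is a fixed matrix of regular functions. Clearing denominators, the coordinates of negative weight on $V$ are determined from $(s,\alpha)$ by $O(e)$ equations of bounded degree. One more application of B\'ezout's inequality bounds the degree of $\bar\fc$.
\end{proof}

\begin{prop}\label{prop-conv}
The matrices $U^{\pm1}$ have entries in $\BB$. The matrices $B_D$ and the structure constants of $*=*_{\hat\tau}$ are convergent.
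\end{prop}

\begin{proof}
By Propositions \ref{prop-poly} and \ref{prop-bound}, the products of $M(-z)^*$ with $M$, with $(z\vartheta_D+D)M$, and with $z\partial_b\bI^0|_{\tau=0}$ have entries in $\BB$. The first product is invertible over $\BB$. So the last two matrices equal $MA^D$ and $MA_b$, with $A^D$ and $A_b$ over $\BB$. By \eqref{eq-B},
\begin{equation}\label{eq-gauge}
z\vartheta_DU+A^DU=UB_D .
\end{equation}
Take $D=\omega$, and drop it from the notation for $A$ and $B$. For $\beta\neq0$,
$$
(|\beta|z+\operatorname{ad}\omega)U_\beta-B_\beta=-A_\beta+\sum_{\substack{\beta'+\beta''=\beta\\ \beta',\beta''\neq0}}(U_{\beta'}B_{\beta''}-A_{\beta'}U_{\beta''}).
$$
Since $B_\beta$ does not involve $z$, this is a division with remainder in the variable $|\beta|z$. In that variable, $\|\cdot\|_{|\beta|}$ is the $\ell^1$ norm. Since $\operatorname{ad}\omega$ is nilpotent, the quotient and the remainder have norm at most $C$ times that of the dividend. Put
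$$
x=\sum_{\beta\neq0}\big(\|U_\beta\|_{|\beta|}+\|B_\beta\|\big)\,c^{|\beta|},\qquad
y=\sum_{\beta\neq0}\|A_\beta\|_{|\beta|}\,c^{|\beta|}.
$$
Then $x\leq C(y+xy+x^2)$ coefficientwise in $c$. Since $y$ converges, so does $x$, by the method of majorants. Thus $U$ has entries in $\BB$. Setting $z=0$ in \eqref{eq-gauge} shows that every $B_D$ converges.

Differentiating Proposition \ref{prop-compare} at $\tau=0$, the operator $(\partial_b\tilde\tau)*$ equals $U^{-1}A_bU|_{z=0}$. So it converges. Applying it to $1$ shows that $\partial_b\tilde\tau=b+O(q)$ converges. These vectors form a basis over $\BB_0$, so all structure constants converge.
\end{proof}

\section{Positivity and Sections}\label{sec-sections}

\noindent
Let $Y$ be a projective manifold, and let $h:Y\to\PP^1$ be a morphism with a free section. We use Notation \ref{notat-main} for $Y$. Fix a very general point $p\in Y$, a free section $\sigma$ through $p$, and a coordinate on the base with $h(p)=0$. Let $W_\beta\subset G^\circ_{1,\beta}$ be the closure of the locus of maps with smooth domain, with $u(\infty)=p$, and with the marking over $t=0$. It is empty or has pure dimension $d(\beta)$. By Proposition \ref{prop-trans} and translation in $t$, the coefficient of $q^\beta$ in $f$ is
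$$
f_\beta(a)=\int_{W_\beta}\ev_1^*a .
$$
In the next two lemmas, $z$ is a positive real number.

\begin{lem}\label{lem-pos}
For every invariant closed subvariety $\Gamma\subset W_\beta$, we have $\int_\Gamma1\geq0$. If $|\beta|z\leq1$, then $|f_\beta(a)|\leq C|a|\,f_\beta(1)$ for every even class $a$.
\end{lem}

\begin{proof}
By \eqref{eq-s} and $\ev_1$, the space $W_\beta$ maps properly to the product of $Y$ with a vector space of positive weights. By Lemma \ref{lem-degen}, $\ev_{1*}[\Gamma]=\sum_jz^{j-\dim\Gamma}Z_j(\Gamma)$, where $Z_j(\Gamma)$ is an effective rational $j$-cycle on $Y$. This proves the first claim. The pullback of $E$ by the marking is an effective divisor on $W_\beta$ of class $|\beta|z-\ev_1^*\omega$. Taking this divisor for $\Gamma$ gives $\deg Z_{j+1}(W_\beta)\leq|\beta|\deg Z_j(W_\beta)$. The second claim follows, since the homology class of an effective cycle is bounded by a constant times its degree.
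\end{proof}

\noindent
Let $H$ be the class of a fiber of $h$. Call $H\cdot\beta$ the \textbf{horizontal degree} of $\beta$, and call $\beta$ \textbf{vertical} if this is zero.

\begin{lem}\label{lem-lower}
If $\beta$ is vertical, $k\geq1$, and $|\beta+k\sigma|z\leq1$, then
$$
f_\beta(1)\leq(kz)^{2k}f_{\beta+k\sigma}(1).
$$
\end{lem}

\begin{proof}
Put $\varphi(w)=(w+1)^{-k}$ and $\sigma_k=\sigma\circ\varphi$. The bundle $\sigma_k^*T_{Y/\PP^1}$ is globally generated, of degree $l=d(k\sigma)-2k$. Choose points $w_1,\dots,w_l\in\CC$ and linear forms $\ell_i$ vanishing at $\sigma_k(w_i)$ that impose independent conditions on the $l$-dimensional space $H^0(\sigma_k^*T_{Y/\PP^1}(-\infty))$. For every $x\in h^{-1}(0)$ near $p$, there is then a unique map $\sigma_{k,x}$ near $\sigma_k$ that lifts $\varphi$, sends $\infty$ to $x$, and satisfies $\ell_i(\sigma_{k,x}(w_i))=0$. It is free.

On $W=W_{\beta+k\sigma}$, the construction \eqref{eq-s} for $h\circ u$ gives $h\circ u=b(t)/a(t)$. Here $a=t^k+a_1t^{k-1}+\dots+a_k$ and $b=b_1t^{k-1}+\dots+b_k$, with $a_j,b_j$ regular functions of weight $j$. Put $\epsilon=a_1/k$, and consider the equations
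\begin{equation}\label{eq-cut}
a(t)=(t+\epsilon)^k,\qquad b(t)=\epsilon^k,\qquad \ell_i(s(\epsilon w_i))=0 .
\end{equation}
These are $2k-1$ homogeneous equations of weight $\leq k$, and $l$ of weight $|\beta+k\sigma|$. Let $\Gamma$ be the union of those components of their zero set that have the expected dimension $d(\beta)+1$ and are not contained in $\{\epsilon=0\}$. Cut by one equation at a time, discarding the components on which it vanishes identically. By Lemma \ref{lem-pos},
$$
\int_{\Gamma\cap\{\epsilon=0\}}1=z\int_\Gamma1\leq z(kz)^{2k-1}(|\beta+k\sigma|z)^l\int_W1\leq(kz)^{2k}f_{\beta+k\sigma}(1).
$$

It remains to bound the left side from below. Every component of $W_\beta$ contains a nonempty open set of maps $u$ with smooth domain and with $x=u(0)$ near $p$, as one sees by translating $t$. Attach the point $w=\infty$ of $\sigma_{k,x}$ to $u$ at $t=0$, and put the marking at $w=0$. The pullback of $T_Y$ is globally generated on both components. So this stable map is a smooth point of $W$. Near it, $\epsilon$ is a smoothing parameter of the node, and $w=t/\epsilon$ is a coordinate on the tail. After division by powers of $\epsilon$, the equations \eqref{eq-cut} become $d(k\sigma)-1$ regular equations. They say that the map, in the coordinate $w$, lifts $\varphi$ and sends $w_i$ into $\{\ell_i=0\}$. On $\{\epsilon=0\}$ their solutions are parameterized by $u$, and so have dimension $d(\beta)$. Hence every local component of the solution set has dimension $d(\beta)+1$ and belongs to $\Gamma$.

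Thus $\Gamma\cap\{\epsilon=0\}$ contains these glued maps. The polynomials \eqref{eq-s} of a glued map are $t^{|k\sigma|}$ times those of $u$, with coefficients of the same weights. The map \eqref{eq-s} is birational from $W_\beta$ to its image. So the left side is at least $\int_{W_\beta}1$.
\end{proof}

\mni
For the rest of the paper, an integer subscript $k$ on a series for $Y$ denotes its part of horizontal degree $k$. In particular, $*_0$ is the vertical quantum product, and $H*_0=H\smile$. Define
\begin{equation}\label{eq-seidel}
\mathsf s=\big((H+\vartheta_H\hat\tau)^{*2}\big)_1=\sum_j\lla\phi_j\rra^{\mathrm{sec}}\phi^j+2H\smile\hat\tau_1 .
\end{equation}
Here $\lla\cdots\rra^{\mathrm{sec}}$ is the sum over classes of horizontal degree $1$, at $\tau=\hat\tau_0$. The second equality holds by the divisor equation and $H^2=0$. Let $\mathsf w=U_0^{-1}1|_{z=0}$. Both $\mathsf s$ and $\mathsf w$ converge, by Proposition \ref{prop-conv}. Define
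$$
\NN_h=\operatorname{span}_K\big\{y(0)\ :\ y\in H^{\mathrm{even}}(Y)\otimes\BB_0[z],\ F_0(y)=0\big\}.
$$

\begin{prop}\label{prop-sections}
For every $k\geq1$, the vertical product $\mathsf s^k*_0\mathsf w$ does not lie in $\NN_h$.
\end{prop}

\begin{proof}
Write $B=B_H$, so that $B_0=H$. Since $\eta\smile H=0$, equation \eqref{eq-B} gives $z\vartheta_HF=FB$. Thus $F_0H=0$, and for $k\geq1$,
$$
F_k=\sum_{j\geq1}F_{k-j}B_j\,\frac{kz+H}{(kz)^2}.
$$
By induction, $z^{2k}F_k=F_0C_k$, where $C_k$ is a matrix over $\BB_0[z]$ with $C_k|_{z=0}=(B_1H)^k/k!^2$. Also $B_1H+HB_1=(B^2)_1$ is the operator $\mathsf s*_0$. Since $F_0H=0$ and $H^2=0$, we get $F_0(B_1H)^k=F_0(\mathsf s*_0)^k$. Using $f=FU^{-1}$,
$$
z^{2k}f_k(1)\in\frac1{k!^2}F_0(\mathsf s^k*_0\mathsf w)+zF_0\big(H^{\mathrm{even}}(Y)\otimes\BB\big).
$$
Suppose that $\mathsf s^k*_0\mathsf w\in\NN_h$. This vector converges, so $\delta\,\mathsf s^k*_0\mathsf w=y(0)$ for some nonzero $\delta\in\BB_0$ and some $y$ as in the definition of $\NN_h$. Then $F_0(y(0))=F_0(y(0)-y)$, and $y(0)-y$ is divisible by $z$. Since $F_0=f_0U_0$, we obtain
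\begin{equation}\label{eq-contra}
\delta\,z^{2k}f_k(1)=z\,f_0(c),\qquad c\in H^{\mathrm{even}}(Y)\otimes\BB .
\end{equation}

Specialize $q^\beta$ to $\exp(-D\cdot\beta)$ for a real class $D$ near a large multiple of $\omega$. The multiple is chosen to dominate the constants $C$ for $\delta$, for $c$, and in Proposition \ref{prop-bound}. The admissible $D$ contain an open set, so we may also assume that $\delta(q)\neq0$. For a series $g=\sum g_\beta(z)q^\beta$, let $[g]_N$ be the sum of the terms with $|\beta|\leq N$, evaluated at $z=1/N$. Put $V_N=[f_0(1)]_N$. The class $\beta=0$ shows that $V_N\geq1$.

By Lemma \ref{lem-pos} and the definition of $\BB$, we have $[f_0(c)]_N=O(V_N)$. So the right side of \eqref{eq-contra} contributes $O(V_N/N)$. By Proposition \ref{prop-bound}, the terms of $[f(1)]_N$ with $|\beta|\geq N/2$ have sum $o(1)$. All terms are nonnegative. Therefore the left side of \eqref{eq-contra} contributes
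$$
(\delta(q)+o(1))\,N^{-2k}[f_k(1)]_N+o(1).
$$
By Lemma \ref{lem-lower}, $N^{-2k}[f_k(1)]_N\geq k^{-2k}q^{k\sigma}(V_N-o(1))$. Dividing by $V_N$ and letting $N\to\infty$ gives $\delta(q)=0$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-GW}}\label{sec-proof}

\noindent
Let $X$ be projective and rationally connected. The involution $(x,x',t)\mapsto(x',x,-t)$ acts freely on $X\times X\times\CC^\times$. Let $Y$ be a smooth projective compactification of the quotient on which $t^2$ extends to a morphism $h:Y\to\PP^1$. Each map $u:\PP^1\to X$ gives a section of $h$, namely $(u(t),u(-t),t)$. Since $X$ is rationally connected, such sections pass through a very general point of $Y$. So $h$ has a free section, \cite[II.3.11]{KRat}.

\mni
Let $i:X\times X\to Y$ be the fiber over $1$. The monodromy exchanges the factors. Hence
\begin{equation}\label{eq-mono}
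i_*(a\otimes1-1\otimes a)=0\qquad\text{for all }a\in H^*(X).
\end{equation}
By the global invariant cycle theorem, \cite{Deligne}, every symmetric class is in the image of $i^*$. In particular, $\beta\mapsto i_*(\beta,0)=i_*(0,\beta)$ is injective. It embeds the Novikov ring of $X$ in that of $Y$, preserving convergence. By base change for virtual classes, $i^*$ carries $*_0$ and $J^Y_0$ to the quantum product and the operator $\bJ$ of $X\times X$ at the point $i^*\hat\tau^Y_0$.

\begin{lem}\label{lem-split}
We have $i^*\hat\tau^Y_0=\hat\tau^X\otimes1+1\otimes\hat\tau^X$. If $i^*a\in\HH\otimes\HH$, then $F^Y_0(a)=(F^X\otimes F^X)(i^*a)$.
\end{lem}

\begin{proof}
First we compare main classes. By Lemma \ref{lem-disc}, for large $m$ the cycle $\fc$ does not depend on the polarization. Near the fiber, $h$ is a product. So for vertical classes, a disc in $Y$ is a disc in $X\times X$ together with a polynomial of degree $\leq m$. Translation in $t$ preserves discs, so we may put the marking over $0$. Projection and stabilization then map $G^\circ$ for $X\times X$ properly to a product of two spaces $G^\circ$ for $X$. Around each fiber, this extends to a proper map of the spaces $\DD^0$. It has degree one, because a smooth disc in $X\times X$ is a pair of smooth discs in $X$. Cycles of normal cones are compatible with such pushforwards and with products, \cite[Section 4.2]{Fulton}. Therefore
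$$
i^*M^Y_0a=(M^X\otimes M^X)\,i^*a\qquad\text{whenever }i^*a\in\HH\otimes\HH .
$$

Let $b\in\HH\otimes\HH$ be symmetric. Choose a vertical series $a$, polynomial in $z$ at each order, with $i^*a=(U^X\otimes U^X)b$. Put $b'=i^*(U^Y_0)^{-1}a$. Then $\bJ^{X\times X}(i^*\hat\tau^Y_0)\,b'=(J^X\otimes J^X)b$. Both operators are $1+O(z^{-1})$, and $b'$ has no negative powers of $z$. So $b'=b$. Pairing with the point class gives the second claim. For $b=1$, the coefficient of $z^{-1}$ gives the first.
\end{proof}

\noindent
Let $A=(H^*(X)\otimes K,*_{\hat\tau^X})$, including the odd classes. By the product formula, the quantum cohomology of a product at a point $\tau_1\otimes1+1\otimes\tau_2$ is the tensor product of the quantum cohomologies at $\tau_1$ and $\tau_2$, \cite{Behrend}, \cite{Kaufmann}. So, after extending scalars, $i^*$ is a ring homomorphism from $*_0$ to $A\otimes A$. Put $\mathsf S=i^*\mathsf s$.

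\begin{lem}\label{lem-ann}
For every $a\in A$, we have $\mathsf S*(a\otimes1-1\otimes a)=0$.
\end{lem}

\begin{proof}
By \eqref{eq-seidel}, $(\mathsf S,\gamma)=\lla i_*\gamma\rra^{\mathrm{sec}}$ for $\gamma\in H^*(X\times X)$. We claim that
$$
\lla i_*\gamma,i_*\gamma'\rra^{\mathrm{sec}}=\lla i_*(\gamma*\gamma')\rra^{\mathrm{sec}} .
$$
The left side is an integral over the Gysin pullback of the virtual class along the point $(1,1)\in\PP^1\times\PP^1$, under $(h\circ\ev_1,h\circ\ev_2)$. Pull back first along the diagonal. On the stack of pointed curves with a map of degree one to $\PP^1$, the preimage of the diagonal is the sum of the boundary divisors where a node separates both markings from the core. Each has multiplicity one. By the splitting axiom, we get a vertical curve carrying both markings, glued to a curve of horizontal degree one. Pulling back along $1\in\PP^1$ restricts the vertical curve to $X\times X$. This proves the claim. So $\mathsf S*\gamma=0$ whenever $i_*\gamma=0$. Now use \eqref{eq-mono}.
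\end{proof}

\noindent
Let $\NN_X$ be the $K$-span of the vectors $y(0)$, for $y\in\HH\otimes\BB_0[z]$ with $F^X(y)=0$.

\begin{prop}\label{prop-field}
The algebra $A$ has a field factor $\be$ that does not lie in $\NN_X$.
\end{prop}

\begin{proof}
Write $A=\prod A_\kappa$ as a product of local algebras with units $\be_\kappa$. In each local factor $A_\kappa\otimes A_{\kappa'}$, the element $\mathsf S$ is nilpotent or invertible. Where it is invertible, Lemma \ref{lem-ann} gives $a\otimes1=1\otimes a$ for all $a$. This forces $\kappa=\kappa'$ and $A_\kappa=K\be_\kappa$. So for large $k$, the class $i^*(\mathsf s^k*_0\mathsf w)=\mathsf S^k*i^*\mathsf w$ is a linear combination of the tensors $\be\otimes\be$, where $\be$ runs over the field factors.

Suppose that every field factor lies in $\NN_X$; this includes the case that there are none. Then this class is a combination of the values at $z=0$ of symmetric tensors $y\otimes y'+y'\otimes y$ with $F^X(y)=F^X(y')=0$. These tensors lift to $H^{\mathrm{even}}(Y)\otimes\BB_0[z]$. By Lemma \ref{lem-split}, $F^Y_0$ kills the lifts, and it kills the kernel of $i^*$. So $\mathsf s^k*_0\mathsf w\in\NN_h$, contrary to Proposition \ref{prop-sections}.
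\end{proof}

\noindent
From now on, all notation refers to $X$. By Hensel's Lemma, $\be$ extends to a field factor $\be(\tau)$ for the product $*_{\hat\tau+\tau}$ over $K[[\tau]]$.

\begin{prop}\label{prop-faithful}
For every nonzero $a\in\HH$, the series $(a,\be(\tau))$ is nonzero.
\end{prop}

\begin{proof}
By \eqref{eq-J}, the operators
$$
\nabla_b=z\partial_b+b*_{\hat\tau+\tau},\qquad\nabla=z\vartheta_\omega+(\omega+\vartheta_\omega\hat\tau)*_{\hat\tau+\tau}
$$
on $\HH\otimes K[[\tau,z]]$ commute. Take $b=1-\be(0)$. Multiplication by $b$ preserves the line spanned by $\be(\tau)$ and the complementary ideal, and modulo $\tau$ it acts on them by $0$ and $1$. Solving order by order in $z$, there is therefore a unique $\Psi=\be(\tau)+z\Psi'$, with $\Psi'$ in the complementary ideal, that spans a $\nabla_b$-stable line. Each of the other operators induces a linear map from this line to the quotient that commutes with $\nabla_b$. Its lowest order term in $z$ intertwines operators with disjoint spectra, so the map is zero. Thus all of the operators preserve the line.

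Suppose that $(a,\be(\tau))=0$. For the vector field $\theta=1-\be(\tau)$, we have
$$
z\partial_\theta\Psi+\Psi-\be(\tau)=\nabla_\theta\Psi=c\Psi
$$
for a scalar $c$, which is divisible by $z$. Pairing with $a$ and looking at the lowest power of $z$ shows that $(a,\Psi)=0$. Applying $\nabla_b$ then gives $(b*_{\hat\tau+\tau}a,\Psi)=0$ for all $b$. Choose $b\in\HH$ with $b\smile a=\eta$, set $\tau=0$, and put
$$
y_j=(-z\vartheta_\omega+B_\omega)^j(b*a).
$$
By Proposition \ref{prop-conv}, $y_j\in\HH\otimes\BB_0[z]$. Since $\nabla$ preserves the line and $B_\omega$ is self-adjoint, $(y_j,\Psi)=0$ for all $j$. The ring $K[[z]]$ is flat over $\BB_0[z]$. So $\Psi$ is a $K[[z]]$-linear combination of vectors $y\in\HH\otimes\BB_0[z]$ that are orthogonal to every $y_j$.

For such a $y$, put $\Theta=-z\vartheta_\omega+\omega$. By \eqref{eq-J} and \eqref{eq-B},
$$
0=(y_j,y)=\big(\Theta^jJ(-z)(b*a),\,J(z)y\big)\qquad\text{for all }j\geq0 .
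$$
Now $J(-z)(b*a)=\eta+O(q)$ and $\Theta\eta=0$, while $(\Theta+ez)^{n+1}$ kills the terms with $|\beta|=e$. Thus $\prod_{e=1}^N(1+\Theta/(ez))^{n+1}$ sends $J(-z)(b*a)$ to $\eta$ plus terms with $|\beta|>N$. Letting $N\to\infty$ gives $F(y)=(\eta,Jy)=0$. Hence $\be=\Psi|_{z=0}$ lies in $\NN_X$, contrary to its choice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The substitution $\tau\mapsto\hat\tau+\tau$ is an automorphism of $\Lambda[[\tau]]$, and idempotents are algebraic over its fraction field. So $\be(\tau)$ gives a field factor $\be$ of $QH(X)$. Since $(a*_\tau\be,1)=(a,\be)$, it is faithful by Proposition \ref{prop-faithful}.

Conversely, a faithful field factor gives $\eta*_\tau\eta\neq0$. So some genus $0$ invariant with two point insertions is nonzero. Then any two points of $X$ lie on a connected chain of rational curves, and $X$ is rationally connected, \cite[IV.3.10]{KRat}.
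\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-GW}]
The manifold $X$ is projective, since $h^{2,0}(X)=0$. Let $\be$ be a faithful field factor. Products of two odd classes are nilpotent, so the pairing vanishes on $\be*_\tau H^{\mathrm{odd}}(X)$. By Poincar\'e duality, $\be$ kills all odd classes.

\mni
\textbf{1.}
Let $\mathcal E$ be the quantum Euler class, the image of the diagonal class under quantum multiplication, \cite{Abrams}. Then $\mathcal E*_\tau\be=\be/(\be,\be)$. So $a_1*_\tau\dots*_\tau a_k*_\tau\mathcal E^g$ is nonzero, and it has nonzero pairing with some $b_1\in\HH$. By the splitting and genus reduction axioms, this pairing is the generating series of the invariants in the statement.

\mni
\textbf{2.}
The first claim says that $a_1*_\tau a_2\neq0$. Apply it to $\eta$ and a nonzero $D\in H^2(X;\QQ)$. Since $D\smile\eta=0$, the divisor equation gives a nonzero invariant with a point insertion and with $D\cdot\beta\neq0$. So these classes $\beta$ span $H_2(X;\QQ)$.

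\mni
\textbf{3.}
By Part 2, $X$ has a nonzero invariant $\langle\eta,\eta,b_1,\dots,b_r\rangle_{0,\beta}$. Algebraic and symplectic Gromov-Witten invariants agree, \cite{Siebert}, and the latter are invariant under symplectic deformation. So every K\"ahler manifold $Z$ in the deformation class has such an invariant. Hence any two points of $Z$ lie on a connected chain of rational curves. By Campana's criterion, $Z$ is Moishezon, \cite{Campana}. Being K\"ahler, it is projective, and then it is rationally connected by \cite[IV.3.10]{KRat}.
\end{proof}

\end{document}
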